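# Parallel Exact Shortest Paths in Cube-Root Depth and Reachability Below the Shortcut Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give new work-efficient parallel algorithms for directed graphs. For every fixed $\varepsilon>0$, with $O(mn^\varepsilon)$ work, we compute exact single-source shortest paths in depth $O(n^{1/3+\varepsilon})$ and single-source reachability in depth $O(n^{3-2\sqrt2+\varepsilon})$, where $3-2\sqrt2<0.172$. On sparse graphs, the best published depth for both problems is $n^{1/2+o(1)}$. The reachability exponent is smaller than the exponent $2/9$ in the known lower bound for shortcut sets of almost-linear size.

The main tool is a decomposition of any DAG into about $k$ rounds of cells. For every choice of sources, apart from very small cells, only cells holding about a $1/k$ fraction of the vertices have to be searched. The work saved on the other cells pays for additional pivots, and the pivots reduce the depth.

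## 1 Introduction

This paper improves the depth of work-efficient parallel algorithms for shortest paths and reachability by polynomial factors. Graphs have $n$ vertices and $m\ge n$ edges. The algorithms are randomized and succeed with high probability.

**Theorem 1.1.** For every fixed $\varepsilon>0$ there is a parallel algorithm that, given a directed graph with polynomially bounded nonnegative integer lengths and a source $s$, computes the exact distances from $s$ and a shortest path tree with $O(mn^\varepsilon)$ work and $O(n^{1/3+\varepsilon})$ depth.

In particular, this bound holds for breadth-first search. For reachability the depth is much smaller.

**Theorem 1.2.** For every fixed $\varepsilon>0$ there is a parallel algorithm that, given a directed graph and a source $s$, finds all vertices reachable from $s$ with $O(mn^\varepsilon)$ work and $O(n^{3-2\sqrt2+\varepsilon})$ depth.

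**Organization.** Sections 1.1–1.3 give background, Section 1.4 introduces our main notion, and Section 1.5 describes the ingredients. Section 2 credits related techniques. The proofs occupy Sections 3–7 and Appendix A.

### 1.1 The Reachability and Shortest-Path Problems

Single-source shortest paths (SSSP) and reachability take near-linear sequential time. They also have parallel algorithms of polylogarithmic depth, but those compute information about all pairs of vertices and use far more work. The central question is how small the depth can be when the work must stay close to $m$.

### 1.2 Prior Work and Square-Root Depth

Fineman [Fin18] obtained near-linear work and depth $\tilde O(n^{2/3})$ for reachability. Jambulapati, Liu and Sidford [JLS19] improved the depth to $n^{1/2+o(1)}$, and Cao, Fineman and Russell [CFR20] matched it for approximate distances. The same depth for exact distances is due to Rozhoň ⓡ Haeupler ⓡ Martinsson ⓡ Grunau ⓡ Zuzic [RHM+23], whose paper is our starting point, and to Cao and Fineman [CF23].

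Recent work goes below $\sqrt n$ on non-sparse graphs [ABPS26, KP26]. Hoppenworth, Li, Mahabadi and Tarnawski [HLMT26] reach depth $(n^\omega/m)^{1/(2\omega-2)}n^{o(1)}$ for SSSP, where $\omega$ is the matrix multiplication exponent. This is still $n^{1/2+o(1)}$ when $m=n^{1+o(1)}$. We do not optimize for density, and on the densest graphs their bound is better than ours.

### 1.3 Issues with Shortcuts

The algorithms above add shortcut edges that make paths short, and then search the augmented graph. This approach has two limits.

**Issue: construction.** Near-linear-size shortcut sets and approximate hopsets with hopbound $\tilde O(n^{1/3})$ exist [KP22, BW23]. The published constructions take polynomially more than linear time, even sequentially.

**Issue: existence.** On some graphs, every shortcut set of size $O(m^{1+\varepsilon})$ leaves diameter $n^{2/9-O(\varepsilon)}$ [HXX25]; see [BFH+26] for this form of the bound. Searching such an augmented graph therefore cannot give Theorem 1.2.

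A shortcut set serves all sources at once. We instead postpone most of the computation until the sources are known.

### 1.4 Ball Structures

Let $\mathrm{Ball}(S,r)=\{v: d(S,v)\le r\}$.

**Definition 1.3.** An *$\alpha$-approximate ball query* of radius $r>0$ takes a vertex set $S$ and returns a set between $\mathrm{Ball}(S,r)$ and $\mathrm{Ball}(S,\alpha r)$. A *ball structure* for a graph $G$ and a radius $r$ preprocesses $G$ and then answers such queries for any $S$.

If all lengths are zero, a ball query is a reachability query. Ball structures are useful because their preprocessing may itself compute exact distances (Lemma 4.3). Preprocessing runs on all parts of a DAG in parallel, and only the queries have to wait for one another.

### 1.5 Our Results

Both theorems rest on the decomposition in Theorem 5.1. From it we derive two ways to shrink an instance. Up to subpolynomial factors, they are as follows.

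- **Splitting** (Lemma 6.1) replaces a query by $Q$ rounds of queries on graphs of size $n/Q^2$. For reachability, these have total size only $n/Q$.
- **Pivoting** (Lemma 6.2) reduces a query to instances of size $n/K$, at a factor $K$ in preprocessing work. Using $h$ rounds lowers the total size of these instances by a factor $h$.

Splitting spends depth and pivoting spends work. Section 7 balances the two. Along the way we show that $n^{o(1)}$-approximate balls suffice for exact distances (Lemma 3.1). The reduction of [RHM+23] needs approximation $1+O(1/\log n)$.

Known reductions give two consequences. Strongly connected components and topological sorting reduce to $O(\log^2 n)$ reachability computations [Sch08], so they inherit the bounds of Theorem 1.2. SSSP with polynomially bounded negative integer lengths reduces to $n^{o(1)}$ computations with nonnegative lengths [ABC+24], so it inherits the bounds of Theorem 1.1.

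## 2 Related Work

**Pivots.** Random pivots go back to Ullman and Yannakakis [UY91]. The trade-off of $Q$ pieces against size $n/Q^2$ underlies [JLS19, CFR20]. The closest relative of Lemma 6.1 is the implicit hopset of [HLMT26], which leaves small blocks unsolved and yields $n^{1/3+o(1)}$ passes in the streaming model. Our new ingredient is the bound on the total size of the cells that a query needs. Lemma 4.4 uses the nested-set sampling idea of Cohen [Coh97].

**Reductions.** Lemma 3.1 combines the boosting of Klein and Subramanian [KS97] with scale-by-scale smoothing as in [BEL20, RHM+23]. Bootstrapping from shorter paths appears in [HJS26a]. Haeupler, Jiang and Saranurak [HJS26b] reduce directed SSSP to DAGs. Appendix A proves a version of their reduction that also applies to pure reachability. It uses ideas from parallel low-diameter decompositions [ABC+24] and path covers [HJS25].

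## 3 Preliminaries and Notation

We may assume that the input has no parallel edges. Put $N=m^2$ and $L=\lceil\log_2N\rceil$, and assume that $N$ is large. From now on $n$ is the number of vertices of the graph at hand, and $n<N$. The notation $\tilde O$ hides factors $L^{O(1)}$, and $A\lesssim B$ means $A\le N^{o(1)}B$.

"W.h.p." means with probability $1-N^{-c}$ for any desired constant $c$. Each random choice is made after the graph it concerns is fixed. We condition on all of the $N^{O(1)}$ such events. Lengths, labels and radii are nonnegative rationals with $\tilde O(1)$ bits over a common denominator.

Given *labels* $x(v)\in[0,\infty]$, the SSSP problem asks for
$$d_x(v)=\min_u\,\big(x(u)+d(u,v)\big).$$
Reachability is the case where all lengths and all finite labels are zero.

An *instance* is a DAG with a given topological order and maximum degree at most $\Delta$. Its *size* is its number of vertices. The bound $\Delta$ is fixed throughout, and work on instances is measured in units of $\Delta$ operations. Scanning an instance in order solves SSSP with $\tilde O(n)$ work and depth.

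A *call* is an invocation of an SSSP algorithm on an instance. The *own* work and depth of a procedure exclude its calls. Reachability procedures make only reachability calls.

### 3.1 Boosting Coarse Balls to Exact Distances

**Lemma 3.1.** Let $\alpha=N^{o(1)}$. SSSP on a digraph $G$ reduces to $N^{o(1)}$ successive $\alpha$-approximate ball queries on subgraphs of $G$ with modified lengths. The remaining computation consists of $N^{o(1)}$ parallel scans of $G$.

*Proof.* Add a source $s$, with an edge of length $x(v)$ to each $v$ of finite label. By bit scaling [Gab85], at a cost of $\tilde O(1)$ repetitions, we may assume that lengths are integers at most $N$. Multiply them by $N^4$.

Suppose all finite distances from $s$ are at most $4r$, where $N^3\le r\le N^6$. Set
$$a=\alpha+1,\qquad \lambda=2^{\lceil\sqrt{L\log a}\rceil},\qquad r_t=\frac{r}{a^{t+1}\lambda^t}.$$
Let $T$ be the least integer with $\lambda^T\ge r$, and let $\alpha'=2a^{T+1}\lambda=N^{o(1)}$.

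*Growing a set.* Let $s\in X$ and $\mathrm{Ball}(X,\rho)\subseteq R'$. Query the graph induced on $R'\setminus X$ with radius $\rho$, from the heads of the edges of length at most $\rho$ that leave $X$. Adding the answer to $X$ gives a set between $\mathrm{Ball}(X,\rho)$ and $\mathrm{Ball}(X,a\rho)$.

*Nested sets.* At stage $t$ we have sets $\{s\}=R_0\subseteq\dots\subseteq R_{\lambda^t}\subseteq\mathrm{Ball}(s,r)$ with $\mathrm{Ball}(R_i,r_t)\subseteq R_{i+1}$. For stage $0$, grow $\{s\}$ with radius $r_0$.

To pass to stage $t+1$, insert $\lambda-1$ sets between $R_i$ and $R_{i+1}$ by growing $R_i$ repeatedly with radius $r_{t+1}$. Since $\lambda a r_{t+1}=r_t$, the $r_{t+1}$-ball of each inserted set lies in $R_{i+1}$. The differences $R_{i+1}\setminus R_i$ are disjoint, so one query on their disjoint union grows all gaps at once. Each vertex stores only the first set containing it.

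*A potential.* Let $\iota(v)$ be the index of the first stage-$T$ set containing $v$, or $\lambda^T$ if there is none. Put $\phi(v)=\lfloor \iota(v)r/(\lambda^T\alpha')\rfloor$. We claim that every edge $(u,v)$ of length $\ell$ satisfies
$$\phi(v)-\phi(u)\le\max(\ell,1).$$
If $\ell>r_0$, this follows from $\phi\le r/\alpha'\le r_0$. Otherwise take the largest $t\le T$ with $\ell\le r_t$. The stage-$t$ property gives $\iota(v)-\iota(u)\le2\lambda^{T-t}$, so before rounding the difference is at most $2r/(\lambda^t\alpha')$. This is at most $r_{t+1}<\ell$ if $t<T$, and at most $1$ if $t=T$. Rounding preserves the integer bound.

*Boosting.* Replace each length $\ell(u,v)$ by $\max(0,\ell(u,v)+\phi(u)-\phi(v))$. The new distance of $v$ lies between $d(s,v)-\phi(v)$ and $d(s,v)-\phi(v)+n$. Every vertex farther than $r$ has $\phi(v)=\lfloor r/\alpha'\rfloor$. Hence after $O(\alpha')$ repetitions all finite distances are at most $2r$, and we halve $r$.

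After $O(\alpha'L)$ repetitions in total, all finite distances are at most $4N^3$. Growing $\{s\}$ once more identifies the reachable vertices. For each of them, the sum of the potentials differs from the original distance by less than $N^4/2$. Rounding to a multiple of $N^4$ gives that distance. ∎

## 4 Schedules and Ball Structures

### 4.1 Schedules

A *schedule* is a sequence of *rounds*, each a family of vertex sets called *cells*. Its size is the sum of the sizes of its cells, counted with repetition.

A path *follows* a schedule if it can be cut into consecutive, vertex-disjoint, possibly empty pieces, such that the $i$-th piece lies in one cell of round $i$. Its subpaths then follow the schedule too.

To *run* a schedule, go through its rounds in order. For all cells of a round in parallel, first relax the edges entering their vertices. Then *process* each cell, which lowers labels inside it. Suppose processing carries a label across each piece of a path at some additive cost. Then the run carries it across the path at the sum of these costs plus the lengths of the edges between pieces.

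**Lemma 4.1.** Let $u\le r$ and $J\ge r/u$. Suppose a cell $C$ has $\alpha$-approximate ball structures for all radii $2^ju\le2r$, $j\ge0$. With $O(J)$ parallel queries we can turn labels $x$ into labels $x'\le x$ such that:

1. If $x(v)\le Ju$ and $C$ contains a path from $v$ to $w$ of length $\ell\le r$, then $x'(w)\le x(v)+4\ell+2u$.
2. If $d(S,v)\le\alpha x(v)$ for all $v$, then the same holds for $x'$. Here $d$ is the distance in the surrounding graph and $S$ is any set.

*Proof.* For each radius $\rho$ and each multiple $t<Ju+\rho$ of $\rho$, query $\{v\in C:x(v)\le t\}$. Lower the labels of the answer to at most $t+\rho$. This makes $O(J)$ queries and preserves (2). For (1), take the least $\rho\ge\ell$ and the least $t\ge x(v)$. Then $t+\rho\le x(v)+2\rho$ and $\rho\le\max(u,2\ell)$. ∎

The *$Q$ blocks* of an instance are $Q$ consecutive intervals of its topological order, each of size at most $\lceil n/Q\rceil$.

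**Corollary 4.2.** Suppose each of the $Q$ blocks has $\alpha$-approximate ball structures for $O(L)$ suitable radii. Then a $6\alpha$-approximate ball query on the instance takes $Q$ steps, each making $O(Q)$ parallel queries to one block.

*Proof.* Give the sources label $0$ and all other vertices label $\infty$. Run the blocks in order, using Lemma 4.1 with $u=r/Q$ and $J=6Q$. Return the vertices of label at most $6r$. ∎

### 4.2 Preprocessing Calls Are Free

We say that the preprocessing of an instance $G$ *uses free calls* if it makes $N^{o(1)}$ rounds of calls, of total size $\lesssim n$, on induced subgraphs of $G$ or its reverse. We leave these calls out of its cost. The next lemma justifies this.

**Lemma 4.3.** Suppose there is an $N^{o(1)}$-approximate ball structure that uses free calls. Suppose its preprocessing and each query take work $\lesssim Wn$ and depth $\lesssim D(n)$, with $D$ nondecreasing. Then SSSP on instances can be solved with work $\lesssim Wn$ and depth $\lesssim D(n)$. The same holds for reachability.

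*Proof.* Apply Lemma 3.1; for reachability, skip this step. For each resulting ball query, build the structures for all $Q$ blocks in parallel and apply Corollary 4.2. Answer the free calls recursively, down to single vertices.

The recursive calls have size at most $\lceil n/Q\rceil$. They form at most $\Gamma$ rounds and have total size at most $\Gamma n$, for some $\Gamma=N^{o(1)}$, $\Gamma\ge2$, that is independent of $Q$. The nonrecursive part has work $\lesssim QWn$ and depth $\lesssim QD(n)$. The total overhead is therefore $\lesssim Q\,\Gamma^{O(L/\log Q)}$. For $Q=2^{\lceil\sqrt{L\log\Gamma}\rceil}$ this is $N^{o(1)}$. ∎

### 4.3 Thin Graphs

Define the *interval*
$$I_r(p,q)=\{v: d(p,v)\le r\text{ and } d(v,q)\le r\}.$$
A graph is *$(b,r)$-thin* if all these intervals have at most $b$ vertices. Induced subgraphs and the reverse of a thin graph are thin.

**Lemma 4.4.** Given an instance, a vertex set $T$ and a radius $r$, we can compute a schedule with $O(L)$ rounds such that:

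1. Each vertex lies in $\tilde O(1)$ cells.
2. Each cell lies in an interval $I_r(p,q)$ with known $p,q\in T$.
3. Each fixed path of length at most $r$ with both ends in $T$ follows the schedule w.h.p.

We use $\tilde O(1)$ parallel calls on the instance and its reverse, own work $\tilde O(n)$ and own depth $\tilde O(1)$. Only distances up to $r$ are needed from the calls.

*Proof.* For each pair $1\le a,b\le L$, repeat the following $O(L)$ times. Sample two subsets of $T$ independently, at rates $2^{-a}$ and $2^{-b}$. Let $p(v)$ minimize $d(\cdot,v)$ over the first sample, and let $q(v)$ minimize $d(v,\cdot)$ over the second. Keep $v$ only if both minimizers are unique and within distance $r$. Vertices with the same pair $(p(v),q(v))$ form a cell.

To find a unique minimizer, split the sample according to each bit of the vertex names and compare the distances from the two halves. The schedule repeats the family of all cells $2L$ times. Properties (1) and (2) are immediate.

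Fix a path $v_0,\dots,v_t$ as in (3). Let $A_i$ be the set of $z\in T$ for which $d(z,v_i)$ is at most the length of the prefix ending at $v_i$. Let $B_i$ be the set of $z\in T$ for which $d(v_i,z)$ is at most the length of the suffix starting at $v_i$. These sets are nonempty, the $A_i$ increase, and the $B_i$ decrease.

Cut the path into at most $2L$ pieces on which the bit lengths $a$ of $|A_i|$ and $b$ of $|B_i|$ are constant. Consider one piece. With constant probability, the sample of rate $2^{-a}$ has exactly one vertex in the largest $A_i$ of the piece, and this vertex lies in the smallest $A_i$. It is then $p(v)$ for every $v$ on the piece. The same holds independently for $q$. So w.h.p. some repetition puts the whole piece in one cell. ∎

**Lemma 4.5.** Given a $(b,r)$-thin instance and labels $x$, we can compute labels $x'\ge d_x$ such that $x'(w)\le x(v)+d(v,w)$ whenever $d(v,w)\le r$. We use $N^{o(1)}$ rounds of calls of size at most $b$ and of total size $\lesssim n$. The own work is $\lesssim n$ and the own depth is $\lesssim1$.

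*Proof.* A single vertex is trivial. Otherwise take $Q=2^{\lceil\sqrt L\rceil}$ blocks. Apply Lemma 4.4 to all blocks in parallel, with $T$ the whole block, and answer its calls recursively. All cells have at most $b$ vertices.

Run the schedules of the blocks in order, processing each cell by a call. Fix one shortest path for each pair at distance at most $r$. W.h.p. all these paths follow the concatenated schedule, which gives the guarantee.

The recursion has $O(\sqrt L)$ levels. Each level multiplies the total size by $\tilde O(1)$ and adds $O(QL)$ rounds. ∎

## 5 The Decomposition Algorithm

Fix $M=\lceil L^{1/4}\rceil$ and $k=2^M$. In a schedule for an $n$-vertex graph, a cell is *large* if it has more than $n/k^M$ vertices, and *small* otherwise.

**Theorem 5.1.** There is a number $\gamma=k^{O(M)}$ with the following property. Given an instance $G$ and a radius $r$, we can compute a schedule with $\tilde O(k)$ rounds and size $\tilde O(n)$ such that:

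1. Each fixed path of length at most $r$ follows it w.h.p.
2. Each large cell $C$ comes with vertices $p_C,q_C$ such that $C\subseteq I_r(p_C,q_C)$.
3. W.h.p., for every $X\subseteq V(G)$, the large cells with $q_C\in X$ and $d(X,p_C)>\gamma r$ have total size $\tilde O(n/k)$.

The algorithm uses free calls, own work $\lesssim n$ and own depth $\lesssim1$.

### 5.1 Intuition Behind the Algorithm

Consider reachability. If $p_C$ is reached, then all of $C$ is reached. If $q_C$ is not reached, then no vertex of $C$ is. Property (3) bounds the total size of the remaining large cells.

The model case is a directed square grid cut into $k\times k$ boxes. The antidiagonals form $O(k)$ rounds. The boundary of a reachable set is a staircase, and it meets only $O(k)$ boxes.

In a general DAG we look for a set, closed under reachability, whose boundary passes through too much of the graph. If one exists, we add its boundary to the boundaries between rounds. A potential argument shows that this happens only $\tilde O(k)$ times. The search is cheap because it takes place on a small sample.

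### 5.2 The Formal Analysis

*Proof of Theorem 5.1.*

**Step 1: Pivots.** Sample a set $P$ at rate $\min(1,cLk^M/n)$, for a large constant $c$. W.h.p. $|P|=O(Lk^M)$, and $P$ meets every interval $I_r(p,q)$ with more than $n/k^M$ vertices. Compute all distances to and from each vertex of $P$.

For a number $s$, call $v$ *unstable* if $d(z,v)$ or $d(v,z)$ lies in $(s,s+2r]$ for some $z\in P$. Consider the values $s=2ri$ with $1\le i\le2|P|k^M$. Each vertex is unstable for at most $2|P|$ of them. Choose one for which the set $Z$ of unstable vertices has size at most $n/k^M$. Define
$$P^-(v)=\{z\in P:d(z,v)\le s\},\qquad P^+(v)=\{z\in P:d(v,z)\le s\}.$$
If $u,v$ are stable and $d(u,v)\le2r$, then
$$P^-(u)\subseteq P^-(v)\quad\text{and}\quad P^+(u)\supseteq P^+(v).\tag{5.1}$$

**Step 2: Levels.** Call $R\subseteq P$ *closed* if, for $z,z'\in P$, the conditions $z\in R$ and $d(z,z')\le2s$ imply $z'\in R$. We build a function $\tau$ on $P$ as a sum of indicators of closed sets, starting from $\tau=0$. Thus $\tau(a)\le\tau(b)$ whenever $a\in P^-(v)$ and $b\in P^+(v)$. Let
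$$F(v)=\{(a,b)\in P^-(v)\times P^+(v):\tau(a)=\tau(b)\}.$$
Let $f_v(R)$ be the fraction of pairs in $F(v)$ with $a\notin R$ and $b\in R$, and let it be $0$ if $F(v)$ is empty. While some closed $R$ has $\sum_vf_v(R)>n/k$, add $\mathbf 1_R$ to $\tau$.

For closed $R$, the number $f_v(R)$ is the average of $\mathbf 1_R(b)-\mathbf 1_R(a)$ over $F(v)$. Maximizing the sum is therefore a maximum-weight closure problem on $|P|$ vertices. This is a minimum cut problem [Pic76], which we solve sequentially in time $|P|^{O(1)}\cdot\tilde O(1)\lesssim 1$.

An iteration removes an $f_v(R)$ fraction of $F(v)$ and adds nothing to it. So the harmonic number of $|F(v)|$ drops by at least $f_v(R)$. These harmonic numbers initially sum to $O(nL)$, so there are $H=O(kL)$ iterations. At the end,
$$\sum_vf_v(R)\le n/k\quad\text{for every closed }R.\tag{5.2}$$

**Step 3: Ranks.** Let $\tau^-(v)$ be the maximum of $\tau$ on $P^-(v)$, or $-1$ if that set is empty. Let $\tau^+(v)$ be the minimum of $\tau$ on $P^+(v)$, or $H+1$ if that set is empty. Let $\hat P^-(v)$ and $\hat P^+(v)$ be the subsets attaining these values. Always $\tau^-(v)\le\tau^+(v)$. In case of equality, $F(v)=\hat P^-(v)\times\hat P^+(v)$ is nonempty.

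Write $\mathrm{len}$ for bit length. Define the lexicographically ordered *rank*
$$\mathrm{rank}(v)=\big(\tau^-(v)+\tau^+(v),\ \mathrm{len}|\hat P^-(v)|-\mathrm{len}|\hat P^+(v)|\big).$$
It takes $\tilde O(k)$ values.

Let $u,v$ be stable with $d(u,v)\le2r$. By (5.1), $\mathrm{rank}(u)\le\mathrm{rank}(v)$. If the ranks are equal, then (5.1) also gives:

$(*)$ $\tau^-(u)=\tau^-(v)$ and $\tau^+(u)=\tau^+(v)$. Moreover, $\hat P^-(u)$ is a subset of $\hat P^-(v)$ of at least half its size, and $\hat P^+(v)$ is a subset of $\hat P^+(u)$ of at least half its size.

**Step 4: The schedule.** Go through the ranks in increasing order. For each, let $T$ be the set of stable vertices of that rank. Append a round with the single cell $Z$, and then the schedule of Lemma 4.4 for $T$ in $G[T\cup Z]$. End with one more round containing $Z$.

There are $\tilde O(k)$ rounds. Each stable vertex lies in $\tilde O(1)$ cells. The vertices of $Z$ contribute $\tilde O(k|Z|)=\tilde O(n/k)$ to the size. The cell $Z$ is small, so Lemma 4.4 gives (2).

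Along a path of length at most $r$, the ranks of stable vertices are nondecreasing. The subpath from the first to the last stable vertex of a given rank lies in $T\cup Z$. Everything between these subpaths lies in $Z$. This proves (1).

**Step 5: Property (3).** Take $\gamma$ with $\gamma r\ge s(2|P|+1)$. Given $X$, let $R$ be the smallest closed set containing $P\cap\mathrm{Ball}(X,s)$. Then $R\subseteq\mathrm{Ball}(X,2s|P|)$.

Let $C$ be a cell counted in (3), and write $p=p_C$ and $q=q_C$. Since $q\in X$, we have $P^+(q)\subseteq R$. Since $d(X,p)>\gamma r$, we have $P^-(p)\cap R=\emptyset$.

As $C$ is large, $I_r(p,q)$ contains some $z\in P$. The vertices $p,q$ are stable, have equal rank, and satisfy $d(p,q)\le2r$. Hence
$$\tau^+(p)\le\tau(z)\le\tau^-(q)=\tau^-(p),$$
so $\tau^-(p)=\tau^+(p)$.

Now let $v\in C$ be stable. Apply $(*)$ to $(p,v)$ and to $(v,q)$. We get $\tau^-(v)=\tau^+(v)$. At least half of $\hat P^-(v)$ lies outside $R$, and at least half of $\hat P^+(v)$ lies in $R$. Thus $f_v(R)\ge1/4$. By (5.2), the counted cells contain at most $4n/k$ distinct stable vertices. The bounds of Step 4 give (3). ∎

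We will apply the theorem recursively to its own cells. Call a family of cells *admissible* if all its large members are counted in (3) for one set $X$. Bounding its large and small cells separately gives
$$\sum_C|C|^{1+1/M}\le n^{1/M}\tilde O(n/k)+(n/k^M)^{1/M}\tilde O(n)=\tilde O\big(n^{1+1/M}/k\big).\tag{5.3}$$
Our hierarchies have $O(L/\log k)$ levels. A loss of $\tilde O(1)$ per level accumulates to at most
$$\Lambda:=2^{L^{4/5}}=N^{o(1)}.$$
Also $\gamma$ and $n^{1/M}$ are at most $\Lambda$. So if we descend only into admissible families, the cells reached at level $i$ have total size $\lesssim n/k^i$.

## 6 Two Ball Structures

### 6.1 Splitting

**Lemma 6.1.** Let $n\ge Q^2\ge1$. With free calls, own work $\lesssim n$ and own depth $\lesssim1$, we can compute a family of induced subgraphs with radii, called *leaves*. Each leaf has size at most $n/Q^2$, and their total size is $\lesssim n$.

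Given $N^{o(1)}$-approximate ball structures for the leaves, an $N^{o(1)}$-approximate ball query on $G$ takes $\lesssim Q$ rounds of leaf queries, own work $\lesssim n$ and own depth $\lesssim Q$. The leaf queries have total size $\lesssim n$. For reachability, they have total size $\lesssim n/Q$.

*Proof.* **Preprocessing.** Build a hierarchy with root $G$ at level $0$. A node $H$ at level $i$ is a leaf if $k^i\ge Q$ and $|H|\le n/Q^2$.

Otherwise apply Theorem 5.1 to $H$ with its radius $r$. Compute the distances in $H$ to $p_C$ and $q_C$ for the $\tilde O(k^M)$ large cells. Each cell of size at most $|H|/\sqrt k$ becomes a child, once for every radius $2^jr/k\le2r$. There are $O(L/\log k)$ levels, so the total size is $\lesssim n$.

**Query at $H$.** Call a large cell *near* if $d_H(S,p_C)\le(\gamma+2)r$. Let $Y$ be the union of the near cells. A cell is *active* if it is small, or if it is large, is not near, and has $d_H(S,q_C)\le2r$. The active cells are admissible, with $X=\mathrm{Ball}_H(S,2r)$. In particular, all of them are children.

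Give $S\cup Y$ label $0$ and run the schedule on the active cells. Process each by Lemma 4.1 with $u=r/k$ and $J=4k+2t$, where $t=\tilde O(k)$ is the number of rounds. Return the vertices of label at most $Ju$. For reachability, process each active cell by a single query from its reached vertices.

**Correctness.** Fix in advance one shortest path for each pair at distance at most $r$ in $H$. W.h.p. all of them follow the schedule. Take such a path starting in $S$, and let $v\notin Y$ lie on it. A large cell containing $v$ is not near and has $d_H(S,q_C)\le2r$, so it is active. Hence the part of the path after its last vertex in $Y$ follows the active cells, and its end receives a label at most $Ju$.

If the children are $\alpha$-approximate, then the answer lies within distance $(\gamma+3)r+\alpha Ju$ of $S$. So $H$ is $(\gamma+3+\tilde O(\alpha))$-approximate, and the root is $N^{o(1)}$-approximate.

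**Work.** For reachability, (5.3) bounds the total size queried at level $i$ by $\lesssim n/k^i$, and leaves have $k^i\ge Q$. In general each active cell is queried $\tilde O(k)$ times, so the bound is $\lesssim n$. The own work at a node is $\lesssim|H|$.

**Rounds.** For $H$ at level $i$, put
$$\mu(H)=Q/k^i+Q\sqrt{|H|/n}.$$
Non-leaves have $\mu(H)\ge1$. Let $z_j$ be the largest size of an active cell in round $j$. The large active cells have total size $\tilde O(|H|/k)$, so Cauchy–Schwarz gives
$$\sum_j\sqrt{z_j}\le\sqrt{\tilde O(k)\cdot\tilde O(|H|/k)}+\tilde O(k)\sqrt{|H|/k^M}=\tilde O\big(\sqrt{|H|}\big).$$
Thus the maxima of $\mu$ over the active cells of each round sum to $\tilde O(\mu(H))$. If each child $C$ needs at most $1+c\,\mu(C)$ rounds, then $H$ needs at most $\tilde O(k+c)\,\mu(H)$. Since $\mu(G)=2Q$, the root needs $\lesssim Q$ rounds. ∎

### 6.2 Pivoting

The next structure also makes *paid* calls, whose cost we track.

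**Lemma 6.2.** Fix constants $\theta,\kappa\in(0,1]$. Let $K=N^\kappa$ and $1\le h\le K^\theta$. There is an $N^{o(1)}$-approximate ball structure that uses free calls, and paid calls of size at most $n/K$, with these bounds:

| | own work | total size of paid calls |
|---|---|---|
| query | $\lesssim Kn$ | $\lesssim n/h$ |
| preprocessing | $\lesssim K^2n$ | $\lesssim Kn/h$ |

Suppose a paid call of size $z$ has depth at most $Dz^\theta$, where $D\ge1$. Then preprocessing and queries have depth $\lesssim D\,(1+h(n/K)^\theta)$. If $h=1$ and all lengths are zero, all calls are reachability calls.

*Proof.* The construction is recursive, and $n=1$ is trivial. Let $\alpha_0\ge1$ bound the approximation of the recursively built structures, and put $\alpha_1=6\alpha_0$.

**The hierarchy.** Let $i_0\ge0$ be the least integer with $k^{i_0}\ge h$. The root $G$ has level $0$. Nodes are of three kinds.

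- A node of size at most $n/K$ is *light*. If its level is $i$, build the present structure on it for all radii $2^jr/k^i\le2r$.
- Any other node at level $i_0$ is *heavy*.
- All remaining nodes are *inner*. Apply Theorem 5.1 to each with radius $r$. Its cells are its children.

The total size is $\lesssim n$, so there are $\lesssim K$ inner nodes.

**The pivots.** The pivots are the vertices $p_C,q_C$ of all large cells in the hierarchy, together with a sample at rate $\min(1,cLK/n)$. There are $\lesssim K$ pivots. W.h.p. they meet every interval $I_r(u,w)$ of $G$ with more than $n/K$ vertices.

For each pivot $z$, compute three $\alpha_1$-approximate balls around $z$:

- $\mathrm{Out}(z)$, of radius $2r$ in $G$;
- $\mathrm{In}(z)$, of radius $2r$ in the reverse of $G$;
- $\mathrm{In}'(z)$, of radius $r'=(2\alpha_1+\gamma+1)r$ in the reverse of $G$.

We obtain them from Corollary 4.2 with $Q_0=2^{\lceil20L/\log_2L\rceil}=N^{o(1)}$ blocks, building the present structure on the blocks and their reverses. All pivots share these block structures and query them in parallel.

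**Query.** A pivot $z$ is *near* if $\mathrm{In}'(z)$ meets $S$. Let $X$ be the set of pivots for which $\mathrm{In}(z)$ meets $S$. Define
$$Y=\bigcup_{z\text{ near}}\mathrm{Out}(z),\qquad U=V(G)\setminus\Big(Y\cup\bigcup_{z\text{ not near}}\mathrm{In}(z)\Big).$$
If $n\le K$, every vertex is a pivot, and we return $Y$. Assume $n>K$.

The graph $G[U]$ is $(n/K,r)$-thin. Indeed, suppose $u,w\in U$ and a pivot $z$ lies in $I_r(u,w)$. Then $w\in\mathrm{Out}(z)$ and $u\in\mathrm{In}(z)$, which is impossible whether or not $z$ is near.

Also $\mathrm{Ball}(S,r)\subseteq Y\cup U$. If a vertex of this ball lies in $\mathrm{In}(z)$, then $d(S,z)\le r+2\alpha_1r\le r'$, so $z$ is near.

The root is *active*. A child $C$ of an active inner node is active if it is small, or if $q_C\in X$ and $p_C$ is not near. We have $X\subseteq\mathrm{Ball}(S,2\alpha_1r)$, so every pivot that is not near is farther than $\gamma r$ from $X$. Distances in a node are at least those in $G$. Hence the active children of each node are admissible, and the active nodes at level $i$ have total size $\lesssim n/k^i$.

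Give $S\cup Y$ label $0$, and run the one-round schedule whose only cell is the root. Process active nodes as follows.

- For an inner node, run its schedule on its active children.
- For a light node at level $i$, apply Lemma 4.1 with $u=r/k^i$ and $J=\lceil\Lambda k^i\rceil$.
- For a heavy node $C$, apply Lemma 4.5 to $G[C\cap U]$, using paid calls.

Return the vertices of label at most $\Lambda r$.

**Correctness.** Fix in advance one shortest path for each pair at distance at most $r$. W.h.p. each follows the root's schedule, each resulting piece follows the schedule of its cell, and so on. A path has at most $(\tilde O(k))^i$ pieces at level $i$.

Take such a path starting in $S$, and consider its part after its last vertex in $Y$. This part lies in $U$. Let $C$ be a large cell containing one of its vertices. Then $d(S,q_C)\le2r$, so $q_C\in X$. The pivot $p_C$ is not near, since otherwise $C\subseteq\mathrm{Out}(p_C)\subseteq Y$. So this part uses only active nodes. Its end receives a label at most
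$$4r+\sum_{i\le i_0}(\tilde O(k))^i\cdot\frac{2r}{k^i}\le\Lambda r.$$

In the other direction, $d(S\cup Y,v)\le\alpha_0x(v)$ holds throughout the run, and $Y\subseteq\mathrm{Ball}(S,\alpha_1r'+2\alpha_1r)$. The approximation is therefore at most $\Lambda^2\alpha_0^2$.

Every recursive construction reaches a single vertex or shrinks the graph by a factor of at least $Q_0/2$. So the recursion has at most $(\log_2L)/10$ levels. The final approximation is at most $\Lambda^{2L^{1/10}}=N^{o(1)}$. All recursively built structures together have size at most $\Lambda^{O(\log L)}n\lesssim n$.

**Query cost.** Computing $X,Y,U$ takes work $\lesssim Kn$. The active heavy nodes have total size $\lesssim n/h$. A light node at level $i$ is queried $\lesssim k^i$ times, so the recursive queries have total size $\lesssim n$. Queries recurse only into light nodes, hence through $O(1/\kappa)$ levels. This gives the first row of the table.

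The nested schedules have $\lesssim h$ rounds. The query depth thus satisfies $T(n)\lesssim1$ for $n\le K$, and otherwise
$$T(n)\lesssim h\big(T(n/K)+D(n/K)^\theta\big).$$
Since $h\le K^\theta$, induction over the $O(1/\kappa)$ levels gives $T(n)\lesssim hD(n/K)^\theta$ for $n>K$.

**Preprocessing cost.** Compute the pivot balls bottom-up through the recursion. At each level we make $\lesssim KQ_0$ queries to each block structure, in $Q_0$ steps. These structures have total size $\lesssim n$. This gives the second row of the table and the depth bound. ∎

## 7 The Recursive Algorithm

### 7.1 Intuition Behind the Algorithm

Split an instance and build a pivoting structure on every leaf. Two kinds of smaller instances result.

Those from preprocessing are numerous, but they avoid the $Q$ sequential rounds of splitting. We give them to an algorithm that uses less work and more depth. Those from the query have small total size, but they are solved sequentially. We give them to an algorithm that uses more work and less depth.

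We therefore construct a family of algorithms with different work budgets that call one another.

### 7.2 The Formal Analysis

Fix $\theta\in(0,1]$. A *ladder* is a set of rungs. Rung $j$ has constants $\beta_j,g_j$, parameters $\chi,\kappa,\eta\ge0$ depending on $j$, and two associated rungs $j'$ and $j''$. We require $\kappa\le1$ and $\eta\le\theta\kappa$, and that $2\chi+\kappa$ is at least some $\zeta>0$ common to all rungs.

For SSSP put $e=\eta$. For reachability require $\eta=0$ and put $e=\chi$. With $t=\theta(2\chi+\kappa)$, each rung must satisfy
$$\beta_j\ge\max\{2\kappa,\ \beta_{j'}+\kappa-\eta,\ \beta_{j''}-e\},\tag{7.1}$$
$$g_j\ge\max\{2\chi+\kappa,\ g_{j'}+\eta-t,\ g_{j''}+\chi+\eta-t\}.\tag{7.2}$$
If $\kappa=0$, the terms involving $j'$ are omitted.

**Proposition 7.1.** For every rung $j$ of a ladder, the problem can be solved on instances with work $\lesssim N^{\beta_j}n$ and depth $\lesssim N^{g_j}n^\theta$.

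*Proof.* We prove the claim for $n<N^{i\zeta}$ by induction on $i$. There are $O(1/\zeta)$ steps, so only finitely many rungs matter and the hidden factors remain $N^{o(1)}$.

Let $Q=N^\chi$, $K=N^\kappa$ and $h=N^\eta$. If $n<Q^2K$, scan the instance in order, with depth $\tilde O(N^{g_j})$. This covers $i=1$.

Otherwise build a ball structure by applying Lemma 6.1 and putting the structure of Lemma 6.2 on each leaf. Send the paid calls of the preprocessing to rung $j'$ and those of a query to rung $j''$. If $\kappa=0$, send the leaf queries directly to rung $j''$. All these calls have size at most $n/(Q^2K)\le n/N^\zeta$, so the induction hypothesis applies.

Preprocessing and one query take work
$$\lesssim n\big(K^2+N^{\beta_{j'}}K/h+N^{\beta_{j''}-e}\big)\lesssim N^{\beta_j}n$$
by (7.1). They take depth
$$\lesssim h\big(N^{g_{j'}}+QN^{g_{j''}}\big)\Big(\frac{n}{Q^2K}\Big)^\theta\lesssim N^{g_j}n^\theta$$
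by (7.2). Lemma 4.3 removes the free calls and turns the structure into the required algorithm. ∎

**A ladder for shortest paths.** Fix $\sigma\in(0,1)$ and a small $\delta>0$. Set
$$\theta=\frac1{1+\sigma+\sigma^2},\qquad \chi=\delta(1-\sigma^3),\qquad \beta_j=2\delta+\delta\sigma^j,\qquad g_j=3\delta+\frac{j\chi}3,$$
for $j=0,1,2,\dots$. Note that $\theta>1/3$. The first terms in (7.1) and (7.2) are satisfied because every rung below has $\kappa\le\chi\le\delta$.

Rung $0$ uses $\kappa=\chi$, $\eta=0$, $j'=3$ and $j''=0$. Here $\beta_0-\beta_3=\kappa$, which gives (7.1). Also $t\ge\chi=g_3-g_0$, which gives (7.2).

Rung $j\ge1$ uses $\kappa=\chi\sigma^{j-1}$, $\eta=\theta\kappa$, $j'=j+2$ and $j''=j-1$. Then
$$\eta=\delta\sigma^{j-1}(1-\sigma)=\beta_{j-1}-\beta_j,\qquad \kappa-\eta=\delta\sigma^j(1-\sigma^2)=\beta_j-\beta_{j+2},$$
which gives (7.1). Also $\eta-t=-2\theta\chi\le-2\chi/3$, which gives (7.2).

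As $\sigma\to1$, the exponent $\theta$ tends to $1/3$.

**A ladder for reachability.** Fix an integer $J\ge2$ and a small $\delta>0$. Set
$$\varphi=\frac\pi{J+1},\qquad \theta=\frac1{3+2\sqrt2\cos\varphi},\qquad y_j=\delta\,2^{-j/2}\sin(j\varphi)\quad(0\le j\le J+1).$$
Then $y_0=y_{J+1}=0$, all other $y_j$ lie in $(0,\delta]$, and
$$y_j+2y_{j+2}=2\sqrt2\cos\varphi\cdot y_{j+1}.$$

For $0\le j\le J$, rung $j$ uses $\kappa=y_j$, $\chi=y_{j+1}$, $j'=j-1$ and $j''=\min(j+1,J)$. Its value of $t$ is $t_j=\theta(2y_{j+1}+y_j)$. Put
$$\beta_j=2\delta+y_1+\dots+y_j,\qquad g_J=3\delta,\qquad g_{j-1}=g_j+t_j.$$
Condition (7.1) is immediate. So is (7.2), except for its last term when $j<J$. That term requires $y_{j+1}\le t_j+t_{j+1}$, and indeed
$$t_j+t_{j+1}=\theta(y_j+3y_{j+1}+2y_{j+2})=y_{j+1}.$$
All $\beta_j$ and $g_j$ are $O(\delta)$. Already $J=3$ gives $\theta=1/5<2/9$. As $J\to\infty$, the exponent tends to $1/(3+2\sqrt2)=3-2\sqrt2$.

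*Proof of Theorems 1.1 and 1.2.* Here $n$ and $m$ again refer to the input. Lemma A.1, preceded by Lemma 3.1 in the case of SSSP, reduces the problem to $N^{o(1)}$ computations on topologically ordered DAGs with $\lesssim n$ vertices and $\lesssim m$ edges.

Choose $\Delta=\Theta(m/n)$. Replace each vertex $v$ of such a DAG by a zero-length path on $O(1+\deg(v)/\Delta)$ vertices. Spread its incoming edges over the first half of the path and its outgoing edges over the second half. This gives an instance of size $\lesssim n$.

Rung $0$ of the appropriate ladder solves it with $mN^{O(\delta)}$ operations and depth $N^{O(\delta)}n^\theta$. Since $N\le n^4$, it remains to take $\theta$ close to its limit and $\delta$ small.

For the shortest path tree, run the algorithm with the positive lengths $n\ell(e)+1$. Let each reached vertex other than $s$ choose a tight incoming edge. These edges form a shortest path tree for $\ell$. Dividing the computed distances by $n$ and rounding down gives the original distances. ∎

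## Appendix A: Graphs with Cycles

In this appendix, work is counted in ordinary operations.

**Lemma A.1.** An $N^{o(1)}$-approximate ball query on a digraph reduces to $N^{o(1)}$ successive SSSP computations on topologically ordered DAGs with $\lesssim n$ vertices and $\lesssim m$ edges. The additional work is $\lesssim m$ and the additional depth is $\lesssim1$. Reachability reduces to reachability on such DAGs in the same way.

*Proof.* Replace each length $\ell$ by $\lfloor n\ell/r\rfloor+1$ and the radius by $2n$. This loses a factor $2$ in approximation and makes all lengths positive integers.

**Itineraries.** An *itinerary* is a schedule with one cell $C_i$ per round and a *price* $c_i\ge\max_{u,v\in C_i}d(u,v)$ for each cell. The cost of following it is the sum of the prices of the cells used and the lengths of the edges between pieces. It is *$(r,\alpha)$-good* if every path of length at most $r$ follows it at cost at most $\alpha$ times its length. Its *multiplicity* is the largest number of cells containing one vertex.

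The singletons, in any order and with price $0$, are $(1/2,1)$-good. Repeating an $(r,\alpha)$-good itinerary $\lambda$ times makes it $(\lambda r,\alpha)$-good, as one sees by cutting a path greedily.

We show how to turn an $(r,\alpha)$-good itinerary of multiplicity $N^{o(1)}$, with $r\le N^{O(1)}$, into an $(r,\tilde O(\alpha))$-good one of multiplicity $O(L^2)$. Alternating this with repetition, for $\lambda=2^{\lceil\sqrt L\rceil}$, gives a $(2n,L^{O(\sqrt L)})$-good itinerary after $O(\sqrt L)$ stages.

**Sweeps.** For $U\subseteq V(G)$ and $\rho\le r$, form a DAG whose vertices are the cells meeting $U$. For each edge $(u,v)$ of $G[U]$ with $u\in C_i$, $v\in C_{i'}$ and $i<i'$, add an edge from $i$ to $i'$ of length $\ell(u,v)+c_{i'}$.

Given $S\subseteq U$, label each cell meeting $S$ with its price and solve SSSP. Let $\Phi_U(S)$ consist of the vertices of $U$ in cells at distance at most $\alpha\rho$. Then
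$$\mathrm{Ball}_{G[U]}(S,\rho)\subseteq\Phi_U(S)\subseteq\mathrm{Ball}_G(S,\alpha\rho).$$
The map $\Phi_U$ preserves unions, so it defines a relation on $U$. It is monotone in $U$, and the reversed DAG computes its inverse. One sweep of the final itinerary answers the query.

**The procedure $\mathrm{Build}(U,\rho)$.** If $\rho<1$, return the singletons of $U$. Otherwise let $g=L^3(L+1)$.

Sweep $g$ times, in both directions, from each of $O(L)$ random vertices of $U$. From the resulting estimates, classify each $v$ as *out-light* or *out-heavy*. W.h.p. out-light vertices have $|\Phi_U^g(v)|\le2|U|/3$, and out-heavy vertices have $|\Phi_U^g(v)|>|U|/2$. Define *in-light* and *in-heavy* using the inverse relation. Each out-light vertex starts as its own *owner*.

To *split* a part $W$ around $A_0\subseteq W$, choose $i$ uniformly from $\{0,\dots,L^3-1\}$. Put $A=\Phi_W^i(A_0)$ and $A^+=\Phi_W(A)$. Replace $W$ by the two parts $W\setminus A$ and $A^+$, in this order. A path in $G[W]$ of length at most $\rho$ lies in $W\setminus A$ before its first vertex in $A$, and in $A^+$ from then on.

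In the part $A^+$, each vertex takes the owner of a vertex of $A_0$ that reaches it under $\Phi_W^{i+1}$. To find one, sample $A_0$ at each rate $2^{-j}$, $O(L)$ times. Sweep separately from the two halves of the sample given by each name bit. W.h.p. each vertex of $A^+$ is reached by exactly one vertex of some sample, and reads off its name.

First split $U$ around its out-light vertices. Then, for each bit in turn, split each part that has owners around the vertices whose owner has that bit equal to $1$. Afterwards each such part has a single owner $z$ and lies in $\Phi_U^g(z)$. So it has at most $2|U|/3$ vertices.

The one part without owners contains only out-heavy vertices. Apply the mirror-image procedure to it, using the in-light vertices and placing $A^+$ before $W\setminus A$. This leaves a part $C$ whose vertices are both out-heavy and in-heavy. For $u,v\in C$, the sets $\Phi_U^g(u)$ and $\Phi_U^{-g}(v)$ intersect, so $d(u,v)\le2g\alpha\rho$.

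Go through the parts in order. Replace each part $W\ne C$ by $\mathrm{Build}(W,\rho)$. Replace $C$ by $\mathrm{Build}(C,\rho/2)$, followed by the cell $C$ with price $2g\alpha\rho$. A piece of a path in $C$ either has length at most $\rho/2$ and uses the recursion, or pays for $C$ at most $4g\alpha$ times its length. By induction, $\mathrm{Build}(V(G),r)$ is $(r,4g\alpha)$-good.

**Multiplicity and cost.** Each branch of the recursion has $O(L)$ invocations of Build, and hence $b=O(L^2)$ splits. Given the past, a split duplicates a vertex with probability at most $L^{-3}$. Up to its $\mu$-th duplication, a vertex takes part in at most $\mu b$ splits. So it is duplicated $\mu$ times with probability at most
$$\binom{\mu b}{\mu}L^{-3\mu}\le2^{-\mu}.$$
W.h.p. every vertex has $O(L)$ copies. Each copy lies in $O(L)$ cells, so the multiplicity is $O(L^2)$.

All parts at the same step are handled together, on the disjoint union of their DAGs. This union has $\lesssim n$ vertices and $\lesssim m$ edges, and there are $\tilde O(1)$ steps.

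**Reachability.** Give every edge length $1$ and ignore prices, requiring only that each cell lie in one strongly connected component. Define $\Phi_U$ by plain reachability in the DAG. The argument is unchanged, with each distance upper bound read as "finite". ∎
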